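\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{THM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{define}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\AvgP}{\mathsf{AvgP}}
\newcommand{\AvgBPP}{\mathsf{AvgBPP}}
\newcommand{\AvgPpoly}{\mathsf{AvgP/poly}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\restate}[2]{\medskip\noindent{\bf #1.} {\sl #2}\medskip}

\begin{document}
\title{Errorless hardness amplification in NP via weak regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
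An errorless heuristic may decline to answer, but may not answer wrongly. Its success rate is the fraction of inputs of length $n$ that it answers. Hardness amplification asks how small a success rate, if it is available for all of $\NP$, already makes $\NP$ easy on average in the sense of Levin. Bogdanov and Safra [FOCS 2007] showed that $(\log n)^{-1/10+o(1)}$ is enough for randomized algorithms and that $n^{-2/9+o(1)}$ is enough for circuits.

We show that $n^{-1+\gamma}$ is enough for randomized algorithms, for every $\gamma>0$. For deterministic algorithms, $n^{-c}$ is enough for every constant $c$, when the hypothesis also covers the tally distribution. This gives the analogue for $\NP$ of an amplification theorem of Hirahara [FOCS 2020] for the polynomial hierarchy. For circuits every inverse polynomial is enough, even one that depends on the language.

In the randomized and circuit settings we only use heuristics that certify non-membership in sparse languages, on an arbitrary inverse polynomial fraction of the inputs. In particular, errorless hardness of $\NP$ for circuits is equivalent to the existence of very sparse hitting sets in $\NP$.

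One of our tools is a weak regularity lemma for product sets, modelled on the one that Bhowmick and Lovett used to list decode Reed-Muller codes.
\end{abstract}

\section{Introduction}

In Levin's theory \cite{Lev86}, a problem is easy on average if it has an algorithm that is always correct and whose running time is polynomial on average. Impagliazzo \cite{Imp95} restated this in terms of \emph{errorless heuristics}, which on every input return either the right answer or the symbol $\bot$. A problem is easy on average exactly when it has an \emph{errorless scheme}: an errorless heuristic that, given $\delta$, runs in time $\poly(n/\delta)$ and returns $\bot$ on at most a $\delta$ fraction of the inputs of length $n$. We write $(\NP,\U)\subseteq\AvgP$ if every language in $\NP$ has a deterministic errorless scheme under the uniform distribution. The classes $\AvgBPP$ and $\AvgPpoly$ are the versions for randomized algorithms and for circuits.

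A scheme must answer almost always. At the other extreme is a heuristic that answers on a polynomially small fraction of the inputs, such as an algorithm that now and then manages to refute a random formula. This paper asks whether the two notions coincide for $\NP$ as a whole. Equivalently, if $\NP$ is hard on average at all, does it contain a language on which efficient algorithms can almost never be sure of the answer?

\subsection{Previous Work}

Amplification within $\NP$ was first studied for heuristics that are allowed to err. O'Donnell \cite{OD04} composed a mildly hard language with a noise sensitive monotone function. Healy, Vadhan and Viola \cite{HVV06} added derandomization and nondeterminism, and reached negligible advantage for balanced languages. Both results concern circuits. Trevisan \cite{Tre05} proved a version for uniform algorithms with advantage $(\log n)^{-\Omega(1)}$; see also \cite{BKS06} and the survey \cite{BT06}.

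Theorems of this kind produce algorithms that err, so they do not yield errorless schemes. The gap is not just technical. Hirahara and Nanashima \cite{HN22} gave an oracle relative to which $\NP$ is easy on average with errors and hard on average without them.

The errorless question was studied by Bogdanov and Safra \cite{BS07}, who proved two results.
\begin{itemize}
\item If every language in $\NP$ has a randomized errorless heuristic with success rate $(\log n)^{-1/10+o(1)}$, then $(\NP,\U)\subseteq\AvgBPP$.
\item If every language in $\NP$ has errorless circuits with success rate $n^{-2/9+o(1)}$, then $(\NP,\U)\subseteq\AvgPpoly$.
\end{itemize}
To our knowledge these bounds have not been improved. Watson \cite{Wat15} studied the query complexity of errorless amplification. Hirahara \cite{Hir20} obtained uniform amplification from inverse polynomial success rate, and even from one-sided heuristics, for the polynomial hierarchy. His hypothesis concerns the higher levels of the hierarchy, and his theorem does not give the corresponding statement for $\NP$.

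\subsection{Our Results}

A \emph{refuter} for $L$ is an algorithm that certifies $x\notin L$ for some inputs $x$, and does not do so for any $x\in L$. We call $L$ \emph{$\theta$-refutable} if a randomized polynomial time refuter succeeds on a $1/\poly(n)$ fraction of $\bits^n$, at every large length $n$ at which $L$ has density at most $\theta(n)$. The polynomial may depend on $L$. Precise definitions are in Section~\ref{sec:prelim}.

\begin{THM}\label{THM:rand}
Let $\gamma>0$. If every language in $\NP$ is $n^{-1+\gamma}$-refutable, then $(\NP,\U)\subseteq\AvgBPP$. In particular, this conclusion holds if every language in $\NP$ has a randomized errorless heuristic with success rate $n^{-1+\gamma}$.
\end{THM}

For deterministic algorithms we can allow any fixed exponent.

\begin{THM}\label{THM:det}
Let $c>0$. Suppose that every language in $\NP$ has a deterministic errorless heuristic with success rate $n^{-c}$, and that every tally language in $\NP$ is in $\mathsf{P}$. Then $(\NP,\U)\subseteq\AvgP$.
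\end{THM}

\begin{remark}
The second assumption is the first one for the distribution concentrated on $1^n$. So both hold if every $\NP$ problem with a samplable distribution has such a heuristic. If $\mathsf{E}$ requires circuits of exponential size, then the proof also applies to randomized heuristics and needs no tally assumption.
\end{remark}

For circuits the exponent may depend on the language, and the languages may be far sparser.

\begin{THM}\label{THM:circ}
Let $0<\gamma<1$. If every language in $\NP$ is $2^{-n^{1-\gamma}}$-refutable by circuits, then $(\NP,\U)\subseteq\AvgPpoly$. In particular, this conclusion holds if for every $L\in\NP$ there is a $c$ such that $L$ has errorless circuits of polynomial size with success rate $n^{-c}$.
\end{THM}

\begin{remark}[Hitting sets]
The converses of Theorems~\ref{THM:rand} and~\ref{THM:circ} are immediate. Thus $(\NP,\U)\not\subseteq\AvgPpoly$ if and only if some $L\in\NP$ has the following property. For every polynomial size circuit family $(C_n)$ and every $c$, there are infinitely many $n$ at which $L$ has density at most $2^{-n^{1-\gamma}}$ and $C_n$ either accepts a member of $L$ or accepts less than an $n^{-c}$ fraction of its inputs.
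\end{remark}

\subsection{Proof overview}

Our weak regularity lemma is modelled on the work of Bhowmick and Lovett \cite{BL14} on list decoding Reed-Muller codes. They first extend the weak regularity lemma of Frieze and Kannan \cite{FK99} to function spaces (see also \cite{TTV09}). As long as some codeword distinguishes the received word from a proxy, that codeword is added to a list and the proxy is refined. A bounded potential stops the process, and the final proxy then controls \emph{every} codeword. A rigidity argument turns this approximate information into exact information. Our proof has a similar shape, with a refuter as the received word and the yes-instances as the codewords. Their lemma does not apply directly, since our sets are sparse and our proxies must be efficiently computable.

\paragraph{A cover for a sparse set.}
Let $B$ be an $\NP$ set. Consider the language whose inputs are a few random lines, and which asks whether some point on them lies in $B$. We show that a refuter for this language gives an efficiently recognizable \emph{cover} $S\supseteq B$, whose density exceeds that of $B$ by a polynomial factor $K$. The factor $K$ is independent of the running time and the success rate of the refuter. We mostly use this with $B=A^w$.

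\paragraph{Weak regularity (a proxy built from a few members).}
Let $s$ be the indicator of a cover of $A^w$, and let $s(z)$ be its average over all extensions of a partial tuple $z$. We extend $z$ by a member $x$ of $A$ whenever $s(z,x)/s(z)$ is too small. This cannot go on for $w$ steps, since $s=1$ on $A^w$. The following is a special case of the resulting lemma.

\restate{Lemma~\ref{lem:reg} (special case)}{Let $s:X^w\to[0,1]$ equal $1$ on $A^w$, and let $\lambda>0$ satisfy $\lambda^w\E[s]\le1$. Then there are $j<w$ and $z\in A^j$ such that $s(z,x)\ge\lambda s(z)$ for every $x\in A$.}

By Markov's inequality, the proxy $\{x:s(z,x)\ge\lambda s(z)\}$ is a cover of $A$ of density at most $1/\lambda$. So the loss drops from $K$ to $K^{1/w}$. A circuit can take $z$ as advice, which leads to Theorem~\ref{THM:circ}. An algorithm has to guess $z$. This works if we allow a few members of $A$ to be missed, and it lets us find witnesses for almost all yes-instances.

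\paragraph{From approximate to exact.}
It remains to certify the no-instances. For Theorem~\ref{THM:rand} we take $w$ much larger than $K$. The tuples with exactly one coordinate outside $A$ are then too numerous to fit in the cover. So we place the input among $w-1$ instances whose witnesses we hold, and a rejection proves that the input is a no-instance. For Theorem~\ref{THM:det} we instead cover the set of yes-instances on which our own witness finder fails. This set is in $\NP$, and we can make its density much smaller than $1/K$.

\medskip
Several ingredients are borrowed. Evaluating a large derandomized tribes function nondeterministically is from \cite{HVV06}. Iterated thresholds, and passing parameters through the input length, are from \cite{Tre05}. The role of pivotal coordinates in errorless amplification was identified in \cite{BS07}. The reduction from search to decision is that of \cite{BCGL92}. The concatenation step in Section~\ref{sec:circ} parallels the stretching of demi-bits in \cite{TZ24}.

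\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Finite sets carry the uniform distribution, and $\mu(A)$ is the density of a subset $A$. For a language $L$ let $L_n=L\cap\bits^n$. For $s:X^w\to[0,1]$ and $z\in X^j$, let $s(z)$ be the average of $s$ over the tuples that begin with $z$. Thus $\E_x[s(z,x)]=s(z)$ for $j<w$, and the empty tuple gives $\E[s]$. A \emph{predictor for $A\subseteq X$ with error $\eta$} is a randomized procedure that outputs $1_A(x)$ with probability at least $1-\eta$, over a uniform $x$ and its coins.

\subsection{Heuristics and Refuters}
Our definition of errorless heuristics follows \cite{BT06}.

\begin{define}[Errorless heuristic]
A randomized algorithm with outputs in $\{0,1,\bot\}$ is \emph{errorless} for $L$ if, on every input, it gives the wrong bit with probability at most $1/4$. It \emph{answers} $x$ if it outputs $\bot$ on $x$ with probability less than $1/4$. It has \emph{success rate} $\eps(n)$ if it answers at least an $\eps(n)$ fraction of $\bits^n$ for all large $n$. Heuristics run in polynomial time. A \emph{scheme} also receives $\delta$, runs in time $\poly(n/\delta)$, and answers at least a $1-\delta$ fraction of $\bits^n$ for all $n$.
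\end{define}

\begin{define}[Refuter]
A randomized algorithm $R$ is a \emph{refuter} for $L$ if $\Pr[R(x)=1]\le1/4$ for every $x\in L$. It \emph{refutes} $x$ if $\Pr[R(x)=1]\ge1/2$. The language $L$ is \emph{$\theta$-refutable} if there are a polynomial time refuter $R$ and a constant $c$ such that $R$ refutes at least an $n^{-c}$ fraction of $\bits^n$, for all large $n$ with $\mu(L_n)\le\theta(n)$.
\end{define}

The same definitions apply to deterministic algorithms and to polynomial size circuits, where all the probabilities are $0$ or $1$. By repetition, the bound $1/4$ for a refuter can be lowered to $\eta$ with $O(\log(1/\eta))$ runs, while it continues to refute the same inputs.

An errorless heuristic with success rate $\eps(n)$ gives a refuter, which outputs $1$ when the heuristic outputs $0$. It refutes at least an $\eps(n)-\mu(L_n)$ fraction of the inputs. So success rate $n^{-c}$ implies $\theta$-refutability for every $\theta=o(n^{-c})$. Hence the second sentences of Theorems~\ref{THM:rand} and~\ref{THM:circ} follow from the first sentences, applied with $\gamma/2$.

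\subsection{Isolation and Derandomization}

\begin{lem}[\cite{VV86}]\label{lem:vv}
Let $W\subseteq\F_2^b$ with $2^{j-2}\le|W|\le2^{j-1}$, and let $h:\F_2^b\to\F_2^j$ be a uniformly random affine map. With probability at least $1/8$, exactly one $v\in W$ has $h(v)=0$.
\end{lem}

The next two results are needed only for Theorem~\ref{THM:det}. Let (D) be the statement that some language in $\mathsf{E}$ requires circuits of size $2^{\Omega(n)}$ at all large lengths $n$.

\begin{lem}[\cite{IW97}]\label{lem:iw}
Assume (D). In time $\poly(m)$ one can compute a list of $m$-bit strings such that, for every circuit of size $m$, the accepted fraction of the list is within $1/10$ of the accepted fraction of $\bits^m$.
\end{lem}

\begin{lem}[\cite{Hir21}, extending \cite{BFP05}]\label{lem:bfp}
Suppose that, for some constant $c$, every language in $\NP$ has a deterministic errorless heuristic with success rate $n^{-c}$, and that every tally language in $\NP$ is in $\mathsf{P}$. Then (D) holds.
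\end{lem}

\section{Weak Regularity}

\begin{lem}\label{lem:reg}
Let $X$ be a finite set, $A\subseteq X$, and $\sigma,\lambda>0$. Let $s:X^w\to[0,1]$ satisfy $s\ge\sigma$ on $A^w$ and $\lambda^w\E[s]\le\sigma$. Fix $0\le\zeta<1$. Call $z\in A^j$, where $0\le j<w$, \emph{regular} if
$$\mu\big(\{x\in A: s(z,x)<\lambda s(z)\}\big)\le\zeta .$$
Then a regular tuple exists. Moreover, if $j$ is uniform in $\{0,\ldots,w-1\}$ and $z$ is uniform in $X^j$, then $z$ is regular with probability at least $\zeta^w/w$.
\end{lem}

\begin{proof}
Consider the following process.
\begin{itemize}
\item Start with the empty tuple $z$.
\item While $z$ is shorter than $w$ and is not regular, choose $x\in A$ with $s(z,x)<\lambda s(z)$ and replace $z$ by $(z,x)$.
\end{itemize}
After $j\ge1$ steps we have $z\in A^j$ and $s(z)<\lambda^j\E[s]$. After $w$ steps this would give $z\in A^w$ with $s(z)<\sigma$, which is impossible. So the process stops at a regular tuple.

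Let $v_j$ be the density in $X^j$ of the tuples that the process can reach, and let $\rho_j$ be the density of the regular tuples in $X^j$. A reachable tuple that is not regular has more than a $\zeta$ fraction of reachable extensions. Hence $v_{j+1}\ge\zeta v_j-\rho_j$. Since $v_0=1$, induction gives $v_j\ge\zeta^j-\sum_{i<j}\rho_i$. As $v_w=0$, we get $\sum_{j<w}\rho_j\ge\zeta^w$.
\end{proof}

When $A$ has constant density and the cover is tight enough, the proxy is close to $A$.

\begin{cor}\label{cor:reg}
Let $0<\zeta\le1/4$, and let $A\subseteq X=\bits^m$ have density $\alpha\in[1/4,3/4]$. Let $s$ be the acceptance probability of a randomized test on $X^w$, with $s\ge1/2$ on $A^w$ and $\E[s]\le e^{\zeta w}\alpha^w/2$. There is a procedure $P_z$, which depends only on $z,w,\zeta$ and calls the test $2^{O(w)}\log(1/\zeta)$ times, with the following property. If $z$ is drawn as in Lemma~\ref{lem:reg}, then with probability at least $\zeta^w/w$ the procedure $P_z$ is a predictor for $A$ with error $17\zeta$.
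\end{cor}

\begin{proof}
On input $x$, the procedure estimates $s(z)$ and $s(z,x)$ by sampling. With probability at least $1-\zeta$ both estimates are within $4^{-w}/20$. It outputs $1$ if the second estimate is at least $2/3$ of the first.

Apply Lemma~\ref{lem:reg} with $\sigma=1/2$ and $\lambda=(1-\zeta)/\alpha\ge1$, and let $z$ be regular. Since $z\in A^j$, we have $s(z)\ge\alpha^w/2\ge4^{-w}/2$. So accurate estimates are within $s(z)/10$. In that case the output is $1$ when $s(z,x)\ge s(z)$, and it is $0$ when $s(z,x)<s(z)/3$.

By regularity, $s(z,x)\ge\lambda s(z)\ge s(z)$ on all of $A$ except a set of density at most $\zeta$. Therefore
$$\E_x\big[1_{x\notin A}\,s(z,x)\big]\le s(z)\big(1-\lambda(\alpha-\zeta)\big)\le5\zeta s(z).$$
By Markov's inequality, the points $x\notin A$ with $s(z,x)\ge s(z)/3$ have density at most $15\zeta$. The total error is at most $\zeta+15\zeta+\zeta$.
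\end{proof}

\section{Proof of Theorem~\ref{THM:rand}}\label{sec:rand}

\restate{Theorem~\ref{THM:rand}}{Let $\gamma>0$. If every language in $\NP$ is $n^{-1+\gamma}$-refutable, then $(\NP,\U)\subseteq\AvgBPP$.}

The proof rests on two lemmas, which hold for every exponent. An \emph{$\NP$ family of degree $a$} assigns to all integers $k\ge2$ and $0\le i<k$ a set $B_{k,i}\subseteq\bits^D$. Here $1\le D\le k^a$, the number $D=D(k,i)$ is computable in time $\poly(k)$, and $\{(1^k,i,y):y\in B_{k,i}\}\in\NP$.

\begin{lem}[Covers]\label{lem:cover}
Let $\beta>0$, and assume that every language in $\NP$ is $n^{-\beta}$-refutable. Let $(B_{k,i})$ be an $\NP$ family of degree $a$, and put
$$K=6k\,(2k^{a+3})^{\beta}.$$
There is a randomized test, running in time $\poly(k)$ given $k,i$ and $y\in\bits^D$, whose acceptance probability $s(y)$ satisfies the following.
\begin{enumerate}
\item For all $k,i$ and all $y\in B_{k,i}$ we have $s(y)\ge3/4$.
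\item For all large $k$ and all $i$ we have $\E[s]\le K\max(\mu(B_{k,i}),2^{-D})$.
\end{enumerate}
\end{lem}

\begin{lem}[Witnesses]\label{lem:wit}
Let $\beta>0$, and assume that every language in $\NP$ is $n^{-\beta}$-refutable. Fix $L\in\NP$ and a verifier for it. There is a randomized algorithm $M(x,\delta)$, running in time $\poly(n/\delta)$, such that for all $n$ and $\delta$,
$$\Pr_{x\in\bits^n,\ \mathrm{coins}}\big[x\in L\text{ and }M(x,\delta)\text{ does not output a witness for }x\big]\le\delta .$$
\end{lem}

\begin{proof}[Proof of Theorem~\ref{THM:rand} assuming Lemmas~\ref{lem:cover} and~\ref{lem:wit}]
We may assume $\gamma<1$. Let $\beta=1-\gamma$ and $a=\lceil7/\gamma\rceil$. Fix $L\in\NP$ and define
$$A_n=\{(u,x)\in\bits\times\bits^n: u=1\text{ or }x\in L\}.$$
Its density $\alpha$ is at least $1/2$. With $w=k^{a-1}$, the sets $B_{k,n}=A_n^w$ form an $\NP$ family of degree $a$. Let $s$ be given by Lemma~\ref{lem:cover}. Our choice of $a$ gives
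\begin{equation}\label{eq:Kw}
K\le12k^{a+4-\gamma(a+3)}\le 12w/k^2 .
\end{equation}

Given $x\in\bits^n$ and $\delta$, let $k=\max(n+1,\lceil1/\delta\rceil,k_0)$ for a large constant $k_0$, and let $\delta'=1/(40w)$. The scheme is as follows.
\begin{enumerate}
\item If $M(x,\delta')$ finds a witness for $x$, output $1$.
\item Generate $w-1$ members of $A_n$ independently. For each one, draw uniform pairs $(u,x')$ until $u=1$ or $M(x',\delta')$ finds a witness for $x'$, and keep that pair. If $k$ draws fail, use $(1,0^n)$.
\item Insert $(0,x)$ among these at a uniformly random position, and run the test on the resulting $w$-tuple. Output $0$ if the test rejects, and $\bot$ otherwise.
\end{enumerate}
The running time is $\poly(k)=\poly(n/\delta)$. The output $1$ is never wrong. If $x\in L$, the tuple in step 3 always lies in $A_n^w$, so the output is $0$ with probability at most $1/4$. Thus the scheme is errorless.

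For $y\in\bits^{n+1}$, let $\rho(y)$ be the average of $s$ over the tuples obtained by inserting $y$ at a uniform position into a uniform member of $A_n^{w-1}$.

\begin{clm}\label{clm:near}
The inputs $x\notin L$ with $\rho(0,x)>1/10$ have density at most $240/k^2$ in $\bits^n$.
\end{clm}

\begin{proof}
The tuples with exactly one coordinate outside $A_n$ split into $w$ disjoint classes, according to the position of that coordinate. Hence
$$w\alpha^{w-1}\,\E_y\big[1_{y\notin A_n}\,\rho(y)\big]\le\E[s]\le K\alpha^w .$$
By \eqref{eq:Kw}, the expectation on the left is at most $12/k^2$. The points outside $A_n$ are the pairs $(0,x)$ with $x\notin L$, so $\E_x[1_{x\notin L}\,\rho(0,x)]\le24/k^2$. Apply Markov's inequality.
\end{proof}

In step 2, a draw is kept with probability at least $1/2$. Conditioned on lying in $A_n$, it is kept with probability at least $1-\delta'$. So each generated member is within statistical distance $\delta'+2^{-k}$ of uniform on $A_n$, and their joint distribution is within $w(\delta'+2^{-k})\le1/20$ of uniform on $A_n^{w-1}$. It follows that a no-instance with $\rho(0,x)\le1/10$ gives $\bot$ with probability at most $3/20$, and so is answered.

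A yes-instance is answered unless step 1 fails on it with probability at least $1/4$. Such instances have density at most $4\delta'$. In total, the unanswered inputs have density at most $240/k^2+4\delta'\le1/k\le\delta$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cover}}

We define a language $L^*$. Consider the lengths
$$N=k^{a+3}+i\,k^{a+1}+\ell,\qquad k\ge2,\quad 0\le i<k,\quad 0\le\ell\le D(k,i).$$
Since $ik^{a+1}+\ell<k^{a+2}$, the length $N$ determines $(k,i,\ell)$, and $N<2k^{a+3}$. At all other lengths $L^*$ is empty.

Write $B=B_{k,i}$. Identify $\bits^D$ with the field $\F$ of order $2^D$, which can be constructed deterministically in time $\poly(D)$ \cite{Sho90}. Let $I\subseteq\F$ consist of the $2^\ell$ strings whose last $D-\ell$ bits are zero. Read the first $2kD\le N$ bits of an input as pairs $(u_1,v_1),\ldots,(u_k,v_k)\in\F^2$. The \emph{points} of the input are
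$$u_t\xi+v_t,\qquad 1\le t\le k,\quad \xi\in I .$$
The input is in $L^*$ if one of its points is in $B$. Then $L^*\in\NP$, since one can guess $t$, $\xi$ and a witness. Each point of a random input is uniform, so
\begin{equation}\label{eq:dens}
\mu(L^*_N)\le k2^\ell\mu(B).
\end{equation}

To \emph{plant} $y\in\F$, choose a uniform input of length $N$ and a uniform pair $(t,\xi)$, and reset $v_t$ to $y-u_t\xi$. For fixed $(t,\xi)$, this gives a uniform input conditioned on its point $(t,\xi)$ being $y$.

Let $R$ be a refuter for $L^*$ with integer exponent $c$. Put $\eps=(2k^{a+3})^{-c}$ and $q=8kD/\eps$. Amplify $R$ so that it outputs $1$ on each member of $L^*$ with probability at most $1/(4q(D+1))$. On input $y$, the test runs $R$ on $q$ independent plantings of $y$, for each $\ell\in\{0,\ldots,D\}$. It rejects if any of these runs outputs $1$.

If $y\in B$, all the plantings are in $L^*$, and a union bound gives the first property.

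For the second property, let $\mu'=\max(\mu(B),2^{-D})$ and $\kappa=K/6$. If $\kappa\mu'>1/2$ there is nothing to prove. Otherwise let $\ell$ be the largest integer with $2^\ell\kappa\mu'\le1$, so that $1\le\ell\le D$. At the corresponding length $N$, \eqref{eq:dens} gives $\mu(L^*_N)\le N^{-\beta}$. Let $g(\omega)=\Pr[R(\omega)=1]$ for $\omega\in\bits^N$. For large $k$ we then have $\E[g]\ge\eps/2$. Let $\varphi(y)$ be the average of $g$ over the plantings of $y$.

\begin{clm}
For large $k$, the set $Y=\{y:\varphi(y)\le\eps/(8k)\}$ has density less than $2^{1-\ell}$.
\end{clm}

\begin{proof}
Otherwise choose $Y'\subseteq Y$ of density exactly $2^{1-\ell}$. Let $Z(\omega)$ be the number of pairs $(t,\xi)$ whose point lies in $Y'$. For fixed $t$ the points are uniform and pairwise independent, so their contribution to $Z$ has mean $2$ and variance at most $2$. By Chebyshev's inequality it is zero with probability at most $1/2$. Different values of $t$ are independent, so $\Pr[Z=0]\le2^{-k}$. Therefore
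$$\E[g]\le2^{-k}+\E[gZ]=2^{-k}+k2^\ell\,\E_y\big[1_{y\in Y'}\,\varphi(y)\big]\le2^{-k}+\eps/4 .$$
For large $k$ this contradicts $\E[g]\ge\eps/2$.
\end{proof}

If $y\notin Y$, then $s(y)\le(1-\eps/(8k))^q\le e^{-D}\le2^{-\ell}$. Hence $\E[s]\le3\cdot2^{-\ell}$. By the maximality of $\ell$, this is less than $6\kappa\mu'=K\mu'$. \qed

\subsection{Proof of Lemma~\ref{lem:wit}}

Corollary~\ref{cor:reg} provides predictors with small constant error, whereas reading off a witness requires inverse polynomial error. As in \cite{Tre05}, we bridge the gap with iterated thresholds.

\begin{clm}\label{clm:thr}
The following holds whenever $\eta>0$ is small enough and $q=\eta^{-2}$ is an integer. Let $A\subseteq X$ have density $\alpha\in[1/4,3/4]$, and let $\tau=\lceil\alpha q\rceil$. Let $A^+\subseteq X^q$ be the set of tuples with at least $\tau$ coordinates in $A$. Then $\mu(A^+)\in[1/4,3/4]$. Moreover, a procedure that depends only on $\eta$ turns any predictor for $A^+$ with error $\eta$ into a predictor for $A$ with error $\eta^{4/3}$, using at most $q^2$ calls.
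\end{clm}

\begin{proof}
The Berry-Esseen theorem gives $\mu(A^+)=1/2\pm O(q^{-1/2})$. By Stirling's formula,
$$\pi:=\Pr[\mathrm{Bin}(q-1,\alpha)=\tau-1]\ge\pi_0:=c_0/\sqrt q$$
for an absolute constant $c_0>0$.

For $G:X^q\to\mathbb{R}$, let $G^*(x)$ be the average of $G$ over the tuples with $x$ inserted at a uniform position, minus $\E[G]$. Note that $\E[G^*]=0$. For $f=1_{A^+}$ we have $f^*(x)=(1_A(x)-\alpha)\pi$. This is at least $\pi_0/4$ on $A$ and at most $-\pi_0/4$ outside $A$.

Let $g$ be the probability that the given predictor outputs $1$, and let $\Delta=g-f$. Then $|\Delta|\le1$ and $\E|\Delta|\le\eta$. The new predictor estimates $g^*(x)$ to within $\pi_0/8$, with failure probability $\eta^2$, and outputs $1$ if the estimate is positive. This takes $O(q\log(1/\eta))\le q^2$ calls. When the estimate is accurate, the output is correct unless $x$ lies in
$$Z=\{x:|\Delta^*(x)|\ge\pi_0/8\}.$$

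Let $\nu=\mu(Z)$. If $q\nu<1$ then $\nu<\eta^2$, so assume $q\nu\ge1$. Put $\psi=1_Z\cdot\mathrm{sign}(\Delta^*)$ and $\Psi(x_1,\ldots,x_q)=\sum_{i}(\psi(x_i)-\E[\psi])$. Then
$$\E[\Delta\Psi]=q\,\E[\Delta^*\psi]\ge c_0\nu\sqrt q/8 .$$
The summands of $\Psi$ are independent and centred, are bounded by $2$, and have variance at most $\nu$. So $\E[\Psi^4]\le4q\nu+3(q\nu)^2\le7(q\nu)^2$. By H\"older's inequality,
$$\E[\Delta\Psi]\le\big(\E|\Delta|^{4/3}\big)^{3/4}\,\E[\Psi^4]^{1/4}\le 2\eta^{3/4}\sqrt{q\nu}.$$
The two bounds give $\nu=O(\eta^{3/2})$. In both cases the error is at most $\nu+\eta^2\le\eta^{4/3}$.
\end{proof}

\paragraph{Encoding the witnesses.}
Assume that witnesses for inputs of length $n$ have exactly $b=b(n)$ bits. Let $J$ be the least power of two with $J\ge b+2$. Consider tuples $(x,h,j,p)$, where $x\in\bits^n$, the map $h:\F_2^b\to\F_2^J$ is affine, and $0\le j,p<J$. These tuples correspond bijectively to the bit strings of a fixed length $\poly(n)$. Let $Q$ be the set of tuples for which $1\le p\le b$ and $x$ has a witness $v$ with $v_p=1$ such that the first $j$ bits of $h(v)$ vanish. To control the density we add two bits:
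$$Q'=\{(u_1,u_2,\omega): u_1=u_2=1,\text{ or }u_1=0\text{ and }\omega\in Q\}.$$
Then $\mu(Q')\in[1/4,3/4]$. A predictor for $Q'$ with error $\eta$ gives one for $Q$ with error $2\eta$.

\begin{clm}\label{clm:search}
Given a predictor for $Q'$ with error $\delta/(64J^2)$, we can find a witness for $x\in L$, except with probability $3\delta/4$ over $x\in\bits^n$ and the coins. This takes $\poly(n/\delta)$ time and calls.
\end{clm}

\begin{proof}
Pick a random $h$ and run the predictor for $Q$ on $(x,h,j,p)$ for all $j,p$. For each $j$, check whether the answers for $p=1,\ldots,b$ spell a witness. By Markov's inequality, for all but a $\delta/2$ fraction of $x$ the predictor has error at most $1/(16J^2)$ conditioned on $x$. For such an $x$, all $J^2$ answers are correct with probability at least $15/16$. If also $x\in L$, then by Lemma~\ref{lem:vv} some $j$ isolates a single witness with probability at least $1/8$. So one attempt succeeds with probability at least $1/16$, and $O(\log(4/\delta))$ attempts all fail with probability at most $\delta/4$.
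\end{proof}

\paragraph{Iterating the thresholds.}
Let $e_0\ge12$ be a constant so large that Claim~\ref{clm:thr} holds for all $\eta\le2^{-e_0}$. Define
$$e_{t+1}=\lfloor4e_t/3\rfloor,\qquad \eta_t=2^{-e_t},\qquad q_t=\eta_t^{-2}.$$
Let $r$ be least with $\eta_r\le\delta/(64J^2)$. Then $e_r=O(\log(2n/\delta))$. Since $e_{t+1}\ge5e_t/4$, we have $\sum_{t<r}e_t\le4e_r$, and so $\prod_{t<r}q_t=\poly(n/\delta)$.

Given thresholds $\tau_t\in\{1,\ldots,q_t\}$ for $0\le t<r$, let $A^{(r)}=Q'$. For $t=r-1,\ldots,0$, let $A^{(t)}$ be the set of $q_t$-tuples with at least $\tau_t$ coordinates in $A^{(t+1)}$. The members of $A^{(0)}$ have length $m=\poly(n/\delta)$. Thresholds are monotone, so membership in $A^{(0)}$ can be certified by witnesses for a subset of the underlying instances of $Q'$.

Call the thresholds \emph{correct} if $\tau_t=\lceil q_t\,\mu(A^{(t+1)})\rceil$ for all $t$. In that case we can apply Claim~\ref{clm:thr} $r$ times. We get $\mu(A^{(0)})\in[1/4,3/4]$, and a predictor for $A^{(0)}$ with error $\eta_0$ yields a predictor for $Q'$ with error $\eta_r$. The number of calls is at most $\prod_{t<r}q_t^2=\poly(n/\delta)$.

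\paragraph{Predicting $A^{(0)}$.}
Let $\zeta=\eta_0/17$, and let $K=6k(2k^5)^\beta$ be the loss in Lemma~\ref{lem:cover} for degree $2$. Choose an integer constant $C$ such that $w=C\lceil\log_2k\rceil$ satisfies $K\le e^{\zeta w}/2$ for all $k\ge2$.

Encode $(n,r,\tau_0,\ldots,\tau_{r-1})$ as an integer $i$ with $O(\log n+\sum_{t<r}e_t)$ bits, using $2e_t$ bits for $\tau_t$. Define $B_{k,i}=(A^{(0)})^w$ if $i$ is such a code and $wm\le k^2$, and define $B_{k,i}=\bits$ otherwise. This is an $\NP$ family of degree $2$. Given $n$ and $\delta$, choose $k=\poly(n/\delta)$ larger than all the codes for our $n$ and $r$, and large enough that $wm\le k^2$ and the second property in Lemma~\ref{lem:cover} holds.

Now guess the thresholds uniformly, and draw $z$ as in Lemma~\ref{lem:reg}. If the thresholds are correct, the test of Lemma~\ref{lem:cover} satisfies the hypotheses of Corollary~\ref{cor:reg} for $A=A^{(0)}$. So with probability at least
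$$\frac{\zeta^w}{w\prod_{t<r}q_t}\ge\frac1{\poly(n/\delta)},$$
the thresholds are correct and $P_z$ predicts $A^{(0)}$ with error $\eta_0$. Call such a guess \emph{good}. For every guess, $P_z$ runs in time $2^{O(w)}\poly(k)=\poly(n/\delta)$.

The algorithm $M$ makes $\poly(n/\delta)$ independent guesses, so that one of them is good with probability at least $1-\delta/4$. For each guess it builds the candidate predictor for $Q'$ and runs the procedure of Claim~\ref{clm:search}. It outputs any valid witness that it finds. Witnesses are checked, so bad guesses do no harm. The guesses are independent of $x$, and hence the failure probability is at most $\delta/4+3\delta/4$. \qed

\section{Proof of Theorem~\ref{THM:det}}

\restate{Theorem~\ref{THM:det}}{Let $c>0$. Suppose that every language in $\NP$ has a deterministic errorless heuristic with success rate $n^{-c}$, and that every tally language in $\NP$ is in $\mathsf{P}$. Then $(\NP,\U)\subseteq\AvgP$.}

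By Lemma~\ref{lem:bfp}, (D) holds. Also, every language in $\NP$ is $n^{-\beta}$-refutable for $\beta=\lceil c\rceil+1$. We use only these two facts.

Fix $L\in\NP$. We first derandomize the algorithm of Lemma~\ref{lem:wit}. Let $M'(x,\delta)$ run $M(x,\delta/2)$ with each string of the list in Lemma~\ref{lem:iw} as its coins, and return any witness found. Then $M'$ succeeds on every $x$ on which $M$ succeeds with probability at least $1/2$. So the yes-instances on which $M'(\cdot,\delta)$ fails have density at most $\delta$.

Let $K=6k(2k^4)^\beta$ be the loss in Lemma~\ref{lem:cover} for degree $1$, and let $\delta_k=1/(Kk^2)$. For $n<k$ define
$$F_{k,n}=\{x\in L_n: M'(x,\delta_k)\text{ finds no witness}\},\qquad B_{k,n}=F_{k,n}\times\bits^{k-n}.$$
Since $M'$ is deterministic and runs in time $\poly(k)$, this is an $\NP$ family of degree $1$. Its verifier may be slow, but $K$ does not depend on the verifier. So for large $k$ the test of Lemma~\ref{lem:cover} has
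$$\E[s]\le K\max(\delta_k,2^{-k})\le1/k^2 .$$

Given $x\in\bits^n$ and $\delta$, let $k=\max(n+1,\lceil1/\delta\rceil,k_0)$ for a large constant $k_0$. If $M'(x,\delta_k)$ finds a witness, output $1$. Otherwise append $k-n$ random bits to $x$ and run the test. Output $0$ if it rejects, and $\bot$ if it accepts.

A wrong output is possible only when $x\in F_{k,n}$, and then it has probability at most $1/4$. By Markov's inequality, the inputs that give $\bot$ with probability at least $1/4$ have density at most $4/k^2\le\delta$. So this is a randomized errorless scheme.

Finally, use Lemma~\ref{lem:iw} to estimate the probabilities of the outputs $0$ and $1$ to within $1/10$. Output a bit if its estimate exceeds $3/8$, and output $\bot$ if neither does. The wrong bit has probability at most $1/4$, so it is never output. On an answered input the right bit has probability more than $1/2$, so it is output. \qed

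\section{Proof of Theorem~\ref{THM:circ}}\label{sec:circ}

\restate{Theorem~\ref{THM:circ}}{Let $0<\gamma<1$. If every language in $\NP$ is $2^{-n^{1-\gamma}}$-refutable by circuits, then $(\NP,\U)\subseteq\AvgPpoly$.}

We use Lemma~\ref{lem:reg} with $\zeta=0$ to remove the sparsity requirement.

\begin{lem}\label{lem:stretch}
Under the hypothesis of Theorem~\ref{THM:circ}, every language in $\NP$ is $1/2$-refutable by circuits.
\end{lem}

\begin{proof}
Fix $L\in\NP$ and let $a=\lceil1/\gamma\rceil$. Define $L'\in\NP$ to be $(L_n)^w$ at length $N=n^{a+1}$, where $w=n^a$, and to be empty at all other lengths. Let $n$ be large, with $\mu(L_n)\le1/2$. Then $\mu(L'_N)\le2^{-n^a}\le2^{-N^{1-\gamma}}$. So there is a circuit $R$ of size $\poly(n)$ that vanishes on $(L_n)^w$ and has $\E[R]\ge\eps$, where $\eps=1/\poly(n)$.

Put $s=1-R/2$ and $\eta=\eps/(2w)$. Then $s=1$ on $(L_n)^w$, and
$$(1+\eta)^w\,\E[s]\le e^{\eps/2}(1-\eps/2)\le1 .$$
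Lemma~\ref{lem:reg}, with $\sigma=1$, $\lambda=1+\eta$ and $\zeta=0$, gives a tuple $z$ such that
$$s(z,x)\ge(1+\eta)s(z)\qquad\text{for every }x\in L_n .$$
On the other hand, $\E_x[s(z,x)]=s(z)$. By Markov's inequality, at least an $\eta/3$ fraction of all $x$ satisfy $s(z,x)<(1+\eta/2)s(z)$. Since $s(z)\ge1/2$, the two thresholds differ by at least $\eta/4$.

By Hoeffding's inequality and a union bound, there is a fixed list of $O(n/\eta^2)$ suffixes whose average estimates $s(z,x)$ to within $\eta/10$ for all $x\in\bits^n$. Hardwire $z$, this list, and the midpoint of the two thresholds. The circuit that outputs $1$ when the estimate is below the midpoint has size $\poly(n)$. It vanishes on $L_n$ and refutes an $\eta/3$ fraction of the inputs. At the remaining lengths use the constant circuit $0$.
\end{proof}

In particular, every language in $\NP$ is $n^{-1/2}$-refutable by circuits. The languages constructed in Section~\ref{sec:rand} do not depend on any refuter, and the algorithms there use refuters only as subroutines, at lengths $\poly(n/\delta)$. We may therefore hardwire the refuting circuits. For every $L\in\NP$, $n$ and $\delta$, this gives a randomized errorless circuit of size $\poly(n/\delta)$ that answers a $1-\delta$ fraction of $\bits^n$.

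Run this circuit $O(n)$ times, and output a bit if it is the only bit that appears in more than $3/8$ of the runs. Otherwise output $\bot$. On each input the wrong bit now has probability less than $2^{-n-1}$. On each answered input, so does $\bot$. By a union bound, some fixing of the coins gives a deterministic errorless circuit that answers a $1-\delta$ fraction of the inputs. \qed

\section{Open Problems}

For circuits, Theorem~\ref{THM:circ} shows that all inverse polynomial success rates lead to the same notion of average-case easiness for $\NP$. For randomized algorithms we reach success rates of $1/n$ and below only under the assumption (D). The proof of Theorem~\ref{THM:rand} needs $w>K$, which forces $\beta<1$. The proof of Theorem~\ref{THM:det} avoids this, but its verifier has to run the witness finder without coins. Can (D) be removed? For uniform algorithms, we also do not know whether the exponent of an errorless heuristic may depend on the language, since we cannot certify that a guessed tuple $z$ is regular.

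The hitting sets given by Theorem~\ref{THM:circ} are $\NP$ sets, and we have no way to sample from them. It would be very interesting to obtain from the same hypothesis a hitting set generator that is computable in polynomial time.

\end{document}
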